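\documentclass[a4paper,12pt,oneside,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathcal F}
\newcommand{\A}{\mathcal A}
\newcommand{\vare}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\1}{\mathbf 1}

\begin{document}
\title[Sign changes of a random multiplicative function]{The number of sign changes\\ of a random multiplicative function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the partial sums of a Rademacher random multiplicative function almost surely change sign $x^{1/2+o(1)}$ times up to $x$. The earlier almost sure lower bounds known to us are smaller than $\log\log x$. We also determine the expected number of sign changes up to a power of $\log x$. The proof has parallels with the conditioning scheme by which Arguin, Bovier and Kistler obtained ergodic theorems for branching Brownian motion.
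\end{abstract}

\maketitle

\section{Introduction and Main Result}

Let $f$ be a Rademacher random multiplicative function on a probability space $(\Omega,\F,\PP)$. It is built from independent variables $f(p)$, indexed by the primes and uniform on $\{-1,1\}$. One sets $f(n)=\prod_{p\mid n}f(p)$ if $n$ is squarefree, and $f(n)=0$ otherwise. We write $\F_y=\sigma(f(p),\,p\le y)$ and
\begin{equation}
M(x)=\sum_{n\le x}f(n),\qquad m(u)=e^{-u/2}M(e^u).
\end{equation}
The model goes back to Wintner \cite{wintner}, who proposed it as a random analogue of the M\"obius function. Note that the variables $f(n)$, $n$ squarefree, are orthonormal.

The partial sums are linked to branching processes through the Euler products
\begin{equation}
F_y(s)=\prod_{p\le y}\big(1+f(p)p^{-s}\big).
\end{equation}
The field $t\mapsto\log|F_y(\frac12+it)|$ resembles a branching random walk at time $\log\log y$, in which the small primes form the early generations. Harper \cite{harper_low} used this picture to find the typical size of $M(x)$. Almost surely, $|M(x)|$ is at most $\sqrt x(\log\log x)^{2+\vare}$ for large $x$ \cite{ltw}, and it exceeds $\sqrt x(\log\log x)^{1/4-\vare}$ for arbitrarily large $x$ \cite{harper_as}.

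This paper is about how often $M$ changes sign. Let $V(a,b)$ be the largest $r$ for which there are integers $a\le n_0<\dots<n_r\le b$ with $M(n_{i-1})M(n_i)<0$ for $1\le i\le r$, and let $V(x)=V(1,x)$. The growth of $V(x)$ for a fixed realization of $f$ has been studied in \cite{ahz,gh,klm}. Our main result determines its exponent.

\begin{thm}[Number of sign changes]\label{thm: main}
Almost surely, for every $\vare>0$ and all sufficiently large $x$,
\begin{equation}\label{eqn: main}
\sqrt x\,\exp\big(-(\log x)^{5/6+\vare}\big)\le V(x)\le \sqrt x\,(\log x)^{3/2+\vare}.
\end{equation}
In particular, $\log V(x)/\log x\to 1/2$. Moreover, for all sufficiently large $x$ there is an integer $X$ such that
\begin{equation}\label{eqn: window}
x\exp\big(-(\log x)^{5/6+\vare}\big)\le X\le \frac x2,\qquad V(X,2X)\ge \sqrt X\,(\log X)^{-3/2-\vare}.
\end{equation}
\end{thm}

If one averages over the realizations, the gap between the bounds is a power of $\log x$ for all $x$.

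\begin{thm}\label{thm: mean}
There are constants $c,C>0$ such that, for all large $x$,
\begin{equation}
c\sqrt x\,(\log x)^{-14}\le \E[V(x)]\le C\sqrt{x\log x}.
\end{equation}
\end{thm}

\begin{rem}
Every sign change produces an integer $n$ with $M(n)=0$, and our upper bounds are proved for the number of these zeros. Both theorems therefore hold for the number of zeros as well.
\end{rem}

The exponent $1/2$ is the one found by Chung and Hunt \cite{chung_hunt} for the zeros of simple random walk. For $M$, much less was known. Aymone, Heap and Zhao \cite{ahz} gave a short proof that $V(x)\to\infty$ almost surely. Geis and Hiary \cite{gh} showed that $V(x)=\Omega((\log\log\log x)^{1/c})$ almost surely, for every $c>2$. The strongest earlier results of which we are aware are the following two, due to Klurman, Lamzouri and Munsch and to Aymone.

\begin{thm}[\cite{klm}]
Almost surely, $V(x)\gg \log\log x/\log\log\log\log x$ for all large $x$.
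\end{thm}

\begin{thm}[\cite{aymone}]
For every $\vare>0$, one has $\E[V(x)]\gg (\log x)(\log\log x)^{-1/2-\vare}$.
\end{thm}

Our proof has parallels with the ergodic theorems of Arguin, Bovier and Kistler \cite{abk_frontier,abk_extremal} for branching Brownian motion. To control a single realization at many times, they condition on an initial stretch of the process. This stretch affects all later times through one random quantity, the derivative martingale of Lalley and Sellke \cite{lalley_sellke}. What remains decorrelates at distant times and obeys a law of large numbers. Here the initial stretch consists of the small primes, and the random quantity is a mean square of $F_y$.

Two ideas are borrowed. The reduction of a conditional variance to an Euler product, and its combination with hypercontractivity, are as in Harper \cite{harper_low,harper_high}, with precursors in \cite{halasz,ltw}. The smallness of the Euler product near $s=1/2$ was already used to detect sign changes in \cite{ahz,gh}. The step from occasional sign changes to a power of $x$ relies on Theorem \ref{thm: averages} below and on a second moment argument for the large primes.

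We do not claim that the secondary exponents $5/6$, $3/2$ and $14$ are optimal, and we do not treat completely multiplicative $f$.

\section{Outline of the Proof}

The upper bounds are elementary, so we describe the lower bound in Theorem \ref{thm: main}. For an integer $X$ and for $X\le n\le 2X$, put
\begin{equation}\label{eqn: phi}
\phi_X(n)=M(n)-\sum_{X<p\le n}f(p),\qquad \Psi(x)=M(x)-\sum_{x/2<p\le x}f(p).
\end{equation}
An integer at most $2X$ with a prime factor larger than $X$ is itself prime. Hence $\phi_X$ is $\F_X$-measurable. Since $\phi_X(2X)=\Psi(2X)$, we have the decomposition
\begin{align}
M(n)&=\Psi(2X)\label{eqn: dec1}\\
&\quad+\phi_X(n)-\phi_X(2X)\label{eqn: dec2}\\
&\quad+\sum_{X<p\le n}f(p).\label{eqn: dec3}
\end{align}

Let $\log X$ be of order $U$. The term \eqref{eqn: dec3} is a simple random walk, independent of $\F_X$, of size $\sqrt{X/U}$. Suppose that \eqref{eqn: dec1} and \eqref{eqn: dec2} are at most of this size for $n\in[2X(1-\eta),2X]$. Then the walk creates about $\eta\sqrt{X/U}$ sign changes, with conditional probability at least of order $\sqrt\eta$. This is shown in Section \ref{sect: walk}. We call such an $X$ a trial.

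We need $\eta$ to be as large as possible, and we need many trials. Both are provided by the next theorem. Fix a smooth function $w\ge0$ supported in $[0,1]$ with $\int w=1$, and let $w_L(v)=w(v/L)/L$.

\begin{thm}\label{thm: averages}
Let $0<\vare<1/100$. There is $c>0$ such that the following holds with probability $1-O(U^{-c})$, as $U\to\infty$ along the powers of two.
\begin{enumerate}
\item[(i)] For all $u,v\in[U+1,5U]$ with $|u-v|\le1/2$,
\[
|m(u)|\le U^{2\vare},\qquad |m(u)-m(v)|\le U^{2\vare}|u-v|^{1/2}+U^{-2}.
\]
\item[(ii)] With $L=U^{1/3+3\vare}$, for all integers $u\in[3U/2,4U]$,
\[
\Big|\int m(u-v)\,w_L(v)\dd v\Big|\le U^{-1/2-\vare/2}.
\]
\end{enumerate}
\end{thm}

Part (i) controls \eqref{eqn: dec2} for $\eta$ slightly smaller than $1/U$. Part (ii) is an ergodic theorem with a rate. It forces \eqref{eqn: dec1} to be small at least once in every interval of length about $L$ in the variable $\log X$. Conditioning on the small primes is essential for both parts. The unconditional high moments of $m(u)$ grow like large powers of $U$, and the unconditional second moment gives only $L^{-1/2}$ in (ii).

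Thus trials occur at spacings of about $U^{1/3}$, and each succeeds with conditional probability about $U^{-1/2}$. Distant trials are decided by disjoint sets of primes. It follows that every interval of length slightly larger than $U^{1/3+1/2}=U^{5/6}$ contains a success. This is carried out in Section \ref{sect: trials}.

\section{Proofs}

Throughout, $\vare\in(0,1/100)$ is fixed and $U$ is a large power of two. The constants $c,C>0$ depend at most on $\vare$ and $w$, and may change from line to line. An event holds \emph{with high probability} if its probability is $1-O(U^{-c})$. By the Borel--Cantelli lemma, such an event almost surely holds for all large $U$. The number of distinct prime factors of $n$ is $\omega(n)$. Besides Mertens' estimates and the prime number theorem, we use two results recalled in the Appendix.

\subsection{The upper bounds and a maximal inequality}\label{sect: upper}

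Let $n\ge4$. Given $\F_{n/2}$, the variable $M(n)$ is a constant plus a simple random walk with $\pi(n)-\pi(n/2)$ steps. Hence
\[
\PP(M(n)=0)\le C\sqrt{(\log n)/n}.
\]
Since $M$ is integer valued and has jumps of size at most one, $V(x)$ is at most the number of zeros $n\le x$. The expectation of this number is at most $C\sqrt{x\log x}$, which is the upper bound in Theorem \ref{thm: mean}. Markov's inequality at $x=2^j$, the Borel--Cantelli lemma and monotonicity in $x$ give the upper bound in \eqref{eqn: main}.

The following crude estimate will be enough on very short intervals.

\begin{lem}\label{lem: maximal}
Let $N$ be a large integer, let $N^{2/3}\le H\le N$, and let $\mathcal N$ be any set of integers. Then
\[
\E\Big[\max_{h\le H}\Big|\sum_{n\in\mathcal N,\ N<n\le N+h}f(n)\Big|^4\Big]\le CH^2(\log N)^4 .
\]
\end{lem}

\begin{proof}
Let $H'\in[N^{1/3},H]$ be a power of two, and consider the consecutive intervals $(N+jH',N+(j+1)H']$ contained in $(N,N+H]$. By Theorems \ref{thm: bonami} and \ref{thm: shiu}, the sum over the elements of $\mathcal N$ in one of them has fourth moment at most
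\[
\Big(\sum_{N+jH'<n\le N+(j+1)H'}3^{\omega(n)}\Big)^2\le CH'^2(\log N)^4 .
\]
There are at most $H/H'$ such intervals, so the largest of these sums has $L^4$ norm at most $C(HH')^{1/4}\log N$. By binary expansion, $(N,N+h]$ is a union of at most one interval of each length $H'$, and of at most $2N^{1/3}$ further integers. Summing over $H'$ shows that the maximum in the statement has $L^4$ norm at most $C\sqrt H\log N+2N^{1/3}\le C\sqrt H\log N$.
\end{proof}

\subsection{Conditioning on the small primes}\label{sect: cond}

Set
\begin{equation}
q=50/\vare,\qquad \log y=U^{1-\vare/q},\qquad T=U^{20},\qquad \mathcal G=[U,5U]\cap T^{-1}\Z .
\end{equation}
Let $m_y$ be defined like $m$, but with the sum restricted to integers whose prime factors are all at most $y$. Let $\mathcal R$ be the set of squarefree integers whose prime factors all exceed $y$, including the integer $1$. By multiplicativity,
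\begin{equation}\label{eqn: factor}
m(u)=\sum_{n\in\mathcal R}\frac{f(n)}{\sqrt n}\,m_y(u-\log n).
\end{equation}
The function $m_y$ is $\F_y$-measurable, vanishes on $(-\infty,0)$, and belongs to $L^1(\R)\cap L^2(\R)$. Its Fourier transform is $F_y(\frac12+it)/(\frac12+it)$.

For a function $G$ and a finite signed measure $\nu$, write
\[
\overline G(u)=T\int_{u-1/T}^uG(v)\dd v,\qquad G*\nu(u)=\int G(u-v)\,\nu(\mathrm dv).
\]
With $\hat\nu(t)=\int e^{-itv}\nu(\mathrm dv)$, Plancherel's identity gives
\begin{equation}\label{eqn: plancherel}
\|m_y*\nu\|_2^2=\frac1{2\pi}\int_\R\frac{|F_y(\frac12+it)|^2}{\frac14+t^2}\,|\hat\nu(t)|^2\dd t .
\end{equation}
We also record that
\begin{equation}\label{eqn: mean F}
\E\big[|F_y(\tfrac12+it)|^2\big]=\prod_{p\le y}(1+1/p)\le C\log y .
\end{equation}
Define the $\F_y$-measurable variables
\begin{equation}
R=\int_{U/4}^\infty m_y(v)^2\dd v,\qquad Y(\nu)=\frac{\|m_y*\nu\|_2^2}{\log y}+TR .
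\end{equation}
The point of the next lemma is that the single variable $Y(\nu)$ controls all times $u$ at once.

\begin{lem}\label{lem: cond}
One has $\E[TR]\le 1/T$. Moreover, let $\nu$ be a signed measure on $[0,U/2]$ of total variation at most $2$. Then, with probability at least $1-CU^{-2}$,
\begin{equation}\label{eqn: cond}
|\overline m*\nu(u)|\le U^{\vare}\,Y(\nu)^{1/2}\qquad\text{for all }u\in\mathcal G .
\end{equation}
\end{lem}

\begin{proof}
Let $\delta=1/\log y$. By orthogonality and the bound $\1_{\{n\le e^v\}}\le(e^v/n)^{1-\delta}$,
\[
\E[m_y(v)^2]\le e^{-\delta v}\prod_{p\le y}(1+p^{\delta-1})\le Ce^{-\delta v}(\log y)^{e}.
\]
Hence $\E[R]\le CU^4\exp(-U^{\vare/q}/4)\le T^{-2}$, which is the first claim.

Let $G=m_y*\nu$ and $u\in\mathcal G$. By \eqref{eqn: factor},
\[
\overline m*\nu(u)=\sum_{n\in\mathcal R}\frac{f(n)}{\sqrt n}\,\overline G(u-\log n).
\]
This is a finite sum, and the variables $f(n)$, $n\in\mathcal R$, are independent of $\F_y$. Put $g(n)=(q-1)^{\omega(n)}\1_{\{n\in\mathcal R\}}$. Theorem \ref{thm: bonami}, applied conditionally, and the Cauchy--Schwarz inequality give
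\begin{equation}\label{eqn: hyper}
\E\big[|\overline m*\nu(u)|^q\,\big|\,\F_y\big]^{2/q}\le\sum_{n\ge1}\frac{g(n)}n\;T\int_{u-\log n-1/T}^{u-\log n}G(v)^2\dd v .
\end{equation}

The term $n=1$ is at most $4TR$ by Minkowski's inequality, because $u-1/T-U/2\ge U/4$. In the other terms $n>y$, and we exchange the sum and the integral. For fixed $v\ge0$, the sum runs over $n\in[N,Ne^{1/T}]$ with $N=e^{u-v-1/T}\le e^{5U}$. It is empty unless $N\ge y/2$. In that case $N/T\ge N^{1/4}$, so Theorem \ref{thm: shiu} yields
\[
T\sum_{N\le n\le Ne^{1/T}}\frac{g(n)}n\le\frac C{\log N}\Big(\frac{\log 2N}{\log y}\Big)^{q-1}\le\frac{CU^{\vare}}{\log y}.
\]
Thus \eqref{eqn: hyper} is at most $CU^\vare Y(\nu)$. By Markov's inequality, the bound in \eqref{eqn: cond} fails at a given $u$ with conditional probability at most $CU^{-q\vare/2}=CU^{-25}$. The set $\mathcal G$ has at most $5U^{21}$ points, and the lemma follows.
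\end{proof}

\subsection{Proof of Theorem \ref{thm: averages}}\label{sect: averages}

We begin with (i). By \eqref{eqn: plancherel}, \eqref{eqn: mean F} and the first claim of Lemma \ref{lem: cond}, we have $\E[Y(\delta_0)]\le C$. Here $\delta_h$ is the Dirac mass at $h$. In the same way, for $1/T\le h\le1$,
\[
\E[Y(\delta_0-\delta_h)]\le C\int_\R\frac{\min(4,t^2h^2)}{t^2}\dd t+\frac1T\le Ch .
\]
There are $O(\log U)$ powers of two $h$ in $[1/T,1]$. With high probability, therefore, $Y(\delta_0)\le U^\vare$, and $Y(\delta_0-\delta_h)\le U^\vare h$ for all of them. Apply Lemma \ref{lem: cond} to these measures, and expand differences of grid points in binary. We find that, with high probability,
\begin{equation}\label{eqn: grid}
|\overline m(u')|\le U^{3\vare/2},\qquad|\overline m(u')-\overline m(v')|\le CU^{3\vare/2}|u'-v'|^{1/2}
\end{equation}
for all $u',v'\in\mathcal G$ with $|u'-v'|\le1$.

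It remains to pass from $\overline m$ to $m$. For $u'\in\mathcal G$, apply Lemma \ref{lem: maximal} with $N=\lfloor e^{u'-1/T}\rfloor$ and $H=2N/T$. The maximum in that lemma exceeds $\sqrt NU^{-3}$ with probability at most $CU^{16}T^{-2}$. Summing over $\mathcal G$ gives $CU^{-3}$. So with high probability, for all $u'\in\mathcal G$ and all $u,v\in[u'-1/T,u']$,
\[
m(v)=\big(1+O(1/T)\big)m(u)+O(U^{-3}).
\]
Averaging over $v$ and using the first bound in \eqref{eqn: grid}, we obtain $|m(u)-\overline m(u')|\le CU^{-3}$. Together with \eqref{eqn: grid}, this proves (i).

For (ii), take $\nu(\mathrm dv)=w_L(v)\dd v$, so that $\hat\nu(t)=\hat w(Lt)$. Let
\[
\ell=LU^{-\vare},\qquad z=e^\ell<y .
\]
We split the integral \eqref{eqn: plancherel} at $|t|=1/\ell$.

Since $\hat w$ decays faster than any power, $|\hat w(Lt)|^2\le CU^{-10}$ for $|t|>1/\ell$. By \eqref{eqn: mean F} and Markov's inequality, this range and the term $TR$ together contribute at most $U^{-9}$ to $Y(\nu)$, with high probability.

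For $|t|\le1/\ell$, the primes up to $z$ act essentially through the single positive number $F_z(\frac12)$. Indeed, a direct computation gives
\[
\E\left[\frac{|1+f(p)p^{-1/2-it}|^2}{(1+f(p)p^{-1/2})^2}\right]=1+\frac{4(1-\cos(t\log p))}{p\,(1-1/p)^2}\le1+\frac{8t^2(\log p)^2}p .
\]
Since $\sum_{p\le z}(\log p)^2/p\le C\ell^2$, it follows that
\[
\E\left[\frac{|F_y(\frac12+it)|^2}{F_z(\frac12)^2}\right]\le C\prod_{z<p\le y}(1+1/p)\le\frac{C\log y}\ell\qquad\text{for }|t|\le1/\ell .
\]
Also $\int|\hat w(Lt)|^2\dd t\le C/L$. By Markov's inequality, with high probability the range $|t|\le 1/\ell$ contributes to $Y(\nu)$ at most
\begin{equation}\label{eqn: inner}
F_z(\tfrac12)^2\,\frac{U^\vare}{\ell L}.
\end{equation}

We now bound $F_z(\frac12)$. The binomial coefficients $\binom{\vare}{2j}$, $j\ge1$, are negative. Hence
\[
\E\big[F_z(\tfrac12)^\vare\big]\le\prod_{p\le z}\Big(1-\frac{\vare(1-\vare)}{2p}\Big)\le C\ell^{-\vare(1-\vare)/2},
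\]
and so $\PP(F_z(\frac12)>\ell^{-1/2+\vare})\le C\ell^{-\vare^2/2}$. Inserting this in \eqref{eqn: inner}, we get with high probability
\[
Y(\nu)\le U^\vare\ell^{-2+2\vare}L^{-1}+U^{-9}\le2U^{5\vare}L^{-3}=2U^{-1-4\vare}.
\]
Lemma \ref{lem: cond} then gives $|\overline m*\nu(u)|\le2U^{-1/2-\vare}$ for all $u\in\mathcal G$. By (i), $|m-\overline m|\le2U^{-2}$ on $[U+2,5U]$. This proves (ii). \qed

\subsection{Sign changes created by the large primes}\label{sect: walk}

For an integer $X$ with $\log X\in[U,5U]$, and for $\eta\in[U^{-7},U^{-1}]$, define the event
\begin{equation}\label{eqn: A}
\A_{X,\eta}=\Big\{|\phi_X(n)|\le3\sqrt{X/U}\text{ for all integers }n\in[2X(1-\eta),2X]\Big\}.
\end{equation}
It belongs to $\F_X$.

\begin{prop}\label{prop: walk}
There is $c_1>0$ such that, on $\A_{X,\eta}$,
\[
\E\big[V(X,2X)\,\big|\,\F_X\big]\ge c_1\eta\sqrt{X/U},\qquad
\PP\Big(V(X,2X)\ge c_1\eta\sqrt{X/U}\ \Big|\ \F_X\Big)\ge c_1\sqrt\eta .
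\]
\end{prop}

\begin{proof}
All probabilities in this proof are conditional on $\F_X$. Let $p_1<\dots<p_J$ be the primes in $(X,2X]$, and let $K$ be the number of those in $[2X(1-\eta),2X]$. The prime number theorem with error $O(x/(\log x)^{10})$ gives $J\asymp X/U$ and $K\asymp\eta J$. We have
\[
M(p_j)=a_j+S_j,\qquad a_j=\phi_X(p_j),\qquad S_j=f(p_1)+\dots+f(p_j).
\]
The $a_j$ are fixed integers and $S$ is a simple random walk.

Let $\mathcal J$ be the set of multiples of $3$ in $(J-K,J-3]$. For $j\in\mathcal J$, choose $s_j\in\{-1,1\}$ with $s_j(a_{j+3}-a_j)\ge0$. Then choose $b_j\in\{-s_j,-2s_j\}$ with $b_j-a_j\equiv j\pmod 2$. Consider the event
\[
E_j=\big\{S_j=b_j-a_j,\ \ f(p_{j+1})=f(p_{j+2})=f(p_{j+3})=s_j\big\}.
\]
On $E_j$ we have $s_jM(p_j)\in\{-1,-2\}$ and $s_jM(p_{j+3})\ge s_jM(p_j)+3\ge1$. So $M$ changes sign in $[p_j,p_{j+3}]$. These intervals have disjoint interiors, whence
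\[
V(X,2X)\ge\Xi:=\sum_{j\in\mathcal J}\1_{E_j}.
\]

On $\A_{X,\eta}$, every $j\in\mathcal J$ satisfies $|b_j-a_j|\le C\sqrt J$ and $j\ge J/2$. The de Moivre--Laplace theorem gives $\PP(E_j)\asymp J^{-1/2}$. For $j<j'$, the event $E_j\cap E_{j'}$ prescribes both $S_j$ and $S_{j'}-S_j$. Its probability is therefore at most $CJ^{-1/2}(j'-j)^{-1/2}$. Consequently,
\[
\E[\Xi]\asymp KJ^{-1/2}\asymp\eta\sqrt{X/U},\qquad\E[\Xi^2]\le CK^{3/2}J^{-1/2}.
\]
By the Paley--Zygmund inequality, $\PP(\Xi\ge\frac12\E[\Xi])\ge c\sqrt{K/J}\ge c\sqrt\eta$.
\end{proof}

\subsection{Trials at distant times}\label{sect: trials}

In this section we take
\[
L=U^{1/3+3\vare},\qquad\eta=U^{-1-5\vare},\qquad\A_X=\A_{X,\eta}.
\]

\begin{lem}\label{lem: trials}
With high probability, every interval of length $L+2$ contained in $[3U/2,4U]$ contains a point $\log X$, with $X$ an integer, such that $\A_X$ occurs.
\end{lem}

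\begin{proof}
We first transfer Theorem \ref{thm: averages}(ii) to the function $\psi(v)=e^{-v/2}\Psi(e^v)$. By \eqref{eqn: phi},
\[
\int(m-\psi)(v)\,w_L(u-v)\dd v=\sum_pc_pf(p),\qquad c_p=\int_{\log p}^{\log2p}e^{-v/2}w_L(u-v)\dd v .
\]
Here $c_p\le C/(L\sqrt p)$, and $c_p=0$ unless $\log p\in[u-L-1,u]$. For $u\in[3U/2,4U]$, Mertens' estimate gives $\sum_pc_p^2\le C/(LU)$. By Hoeffding's inequality, the sum exceeds $\frac12U^{-1/2}$ in absolute value with probability at most $2e^{-cL}$. Hence, with high probability,
\begin{equation}\label{eqn: psi}
\Big|\int\psi(v)\,w_L(u-v)\dd v\Big|<U^{-1/2}\qquad\text{for all integers }u\in[3U/2,4U].
\end{equation}

Next we control the sums over primes in short intervals. Consider the $O(U/\eta)$ cells $(e^{j\eta},e^{(j+1)\eta}]$ with $j\eta\in[U,5U]$. The $j$-th cell contains at most $2\eta e^{j\eta}$ primes. By the inequalities of L\'evy and Hoeffding, the partial sums of $f(p)$ in this cell all stay below $e^{j\eta/2}/(100\sqrt U)$ in absolute value, except with probability $4\exp(-cU^{5\vare})$. The interval $[2X(1-\eta),2X]$ meets at most three cells. So with high probability, whenever $\log X\in[U+1,4U]$,
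\begin{equation}\label{eqn: primes}
\Big|\sum_{n<p\le2X}f(p)\Big|\le\tfrac12\sqrt{X/U}\qquad\text{for all }n\in[2X(1-\eta),2X].
\end{equation}

Assume now that \eqref{eqn: psi}, \eqref{eqn: primes} and Theorem \ref{thm: averages}(i) hold. Fix an integer $u\in[3U/2,4U]$. We claim that $|\psi(v)|\le U^{-1/2}$ for some $v\in[u-L,u]$. Suppose not. Then $|\Psi|>2$ on $[e^{u-L},e^u]$. The function $\Psi$ jumps only at integers, and by at most $2$. So $\psi$ has constant sign on $[u-L,u]$ and exceeds $U^{-1/2}$ there in absolute value, which contradicts \eqref{eqn: psi}.

For such a $v$, let $X=\lfloor e^v/2\rfloor$. Then $\log X\in[u-L-1,u]$ and
\[
|\phi_X(2X)|=|\Psi(2X)|\le\sqrt{(2X+2)/U}+2\le2\sqrt{X/U}.
\]
For $n\in[2X(1-\eta),2X]$, write $M(n)=\sqrt n\,m(\log n)$. Theorem \ref{thm: averages}(i) gives
\[
|M(n)-M(2X)|\le C\sqrt X\big(U^{2\vare}\sqrt\eta+U^{-2}+\eta U^{2\vare}\big)\le\tfrac12\sqrt{X/U}.
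\]
Finally,
\[
\phi_X(n)-\phi_X(2X)=M(n)-M(2X)+\sum_{n<p\le2X}f(p).
\]
With \eqref{eqn: primes}, this shows that $\A_X$ occurs. Every interval as in the statement contains $[u-L-1,u]$ for some integer $u\in[3U/2,4U]$, so the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
The upper bound was proved in Section \ref{sect: upper}. The lower bound in \eqref{eqn: main} follows from \eqref{eqn: window} with a smaller $\vare$. It remains to prove \eqref{eqn: window}.

Let $D=U^{5/6+7\vare}$ and $I=\lfloor D/(2L)\rfloor$. Fix an integer $u_0\in[2U,4U]$, and let $\mathcal X$ be the set of integers in $[e^{u_0-D},e^{u_0}/2]$. With $\min\emptyset=\infty$, define
\[
\tau_1=\min\{X\in\mathcal X:\A_X\text{ occurs}\},\qquad
\tau_{i+1}=\min\{X\in\mathcal X:X\ge2\tau_i,\ \A_X\text{ occurs}\}.
\]
These are stopping times for the filtration $(\F_X)$. Call $X$ \emph{successful} if $V(X,2X)\ge c_1\eta\sqrt{X/U}$. This event belongs to $\F_{2X}$.

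Let $B_0=\Omega$. For $i\ge1$, let $B_i$ be the event that $\tau_i<\infty$ and none of $\tau_1,\dots,\tau_i$ is successful. The event $B_{i-1}\cap\{\tau_i=X\}$ belongs to $\F_X$, because $2\tau_{j}\le\tau_i$ for $j<i$. It is also contained in $\A_X$. Proposition \ref{prop: walk} therefore gives $\PP(B_i)\le(1-c_1\sqrt\eta)\,\PP(B_{i-1})$. Since $I\asymp U^{1/2+4\vare}$,
\begin{equation}\label{eqn: failure}
\PP(B_I)\le\exp(-c_1I\sqrt\eta)\le\exp(-cU^{3\vare/2}).
\end{equation}

On the event of Lemma \ref{lem: trials}, induction shows that $\log\tau_i\le u_0-D+i(L+3)\le u_0-1$ for all $i\le I$. In particular $\tau_I<\infty$. Sum \eqref{eqn: failure} over the $O(U)$ values of $u_0$. We conclude that, with high probability, for every integer $u_0\in[2U,4U]$ the set $\mathcal X$ contains a successful $X$. Almost surely this holds for all large $U$.

Given a large $x$, let $u_0=\lfloor\log x\rfloor$ and choose $U$ with $u_0\in[2U,4U]$. The successful $X$ satisfies
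\[
xe^{-D-1}\le X\le x/2,\qquad V(X,2X)\ge c_1\sqrt X\,U^{-3/2-5\vare}.
\]
Since $U\le\frac12\log x$ and $U\le\log X$, this is \eqref{eqn: window} with $7\vare$ in place of $\vare$. Letting $\vare$ tend to zero along a sequence completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm: mean}}

Only the lower bound remains. By monotonicity we may assume that $x=2X$ with $X$ an integer. Choose $U$ with $\log X\in[U,2U)$, and let $\eta=U^{-7}$. By Proposition \ref{prop: walk}, it suffices to show that
\begin{equation}\label{eqn: prob A}
\PP(\A_{X,\eta})\ge cU^{-13/2}.
\end{equation}

Write $\Psi(x)=A+B$, where
\[
B=\sum_{x^{2/3}<p\le X}f(p)M(x/p)
\]
and $A$ is the sum of $f(n)$ over the $n\le x$ with no prime factor larger than $x^{2/3}$. Given $\F_{x^{2/3}}$, the variable $A$ is constant, and $B$ is a sum of independent symmetric terms bounded by $x^{1/3}$. The conditional variance of $B$ is $\Sigma^2=\sum_{x^{2/3}<p\le X}M(x/p)^2$. Orthogonality, Mertens' estimate, and Theorems \ref{thm: bonami} and \ref{thm: shiu} give
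\[
\E[A^2]\le x,\qquad\E[\Sigma^2]\ge c_0x,\qquad
\E[\Sigma^4]^{1/2}\le\sum_{x^{2/3}<p\le X}\ \sum_{k\le x/p}3^{\omega(k)}\le CxU^2,
\]
for some constant $c_0>0$.

Let $\mathcal B=\{4\Sigma^2\ge c_0(x+A^2)\}$. Then $\E[\Sigma^2\1_{\mathcal B^c}]\le c_0x/2$. By H\"older's inequality,
\[
c_0x/2\le\E[\Sigma^2\1_{\mathcal B}]\le\E[\Sigma^{-1}\1_{\mathcal B}]^{2/5}\,\E[\Sigma^4]^{3/5}.
\]
Hence $\E[\Sigma^{-1}\1_{\mathcal B}]\ge cx^{-1/2}U^{-6}$. On $\mathcal B$ we have $|A|\le C\Sigma$ and $\Sigma\ge c\sqrt x$. The Berry--Esseen theorem then yields, on $\mathcal B$,
\[
\PP\Big(|A+B|\le\sqrt{X/U}\ \Big|\ \F_{x^{2/3}}\Big)\ge\frac{c\sqrt{X/U}-Cx^{1/3}}\Sigma\ge\frac{c\sqrt{X/U}}{2\Sigma}.
\]
Taking expectations, we obtain $\PP\big(|\phi_X(2X)|\le\sqrt{X/U}\big)\ge cU^{-13/2}$.

The increments of $\phi_X$ are sums of $f(n)$ over composite $n$. By Lemma \ref{lem: maximal}, the oscillation of $\phi_X$ on $[2X(1-\eta),2X]$ exceeds $2\sqrt{X/U}$ with probability at most $C\eta^2U^6=CU^{-8}$. This proves \eqref{eqn: prob A} and the theorem. \qed

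\appendix
\section{Hypercontractivity and short sums}

The variables $f(n)$, $n$ squarefree, are the Walsh functions generated by the signs $f(p)$. Bonami's inequality therefore takes the following form.

\begin{thm}[\cite{bonami}]\label{thm: bonami}
For every real $q\ge2$ and every finitely supported real sequence $(a_n)$,
\[
\E\Big[\Big|\sum_na_nf(n)\Big|^q\Big]^{2/q}\le\sum_na_n^2\,(q-1)^{\omega(n)}.
\]
\end{thm}

We also use a special case of Shiu's bound for multiplicative functions in short intervals. See \cite{nt} for the uniformity in $g$.

\begin{thm}[\cite{shiu}]\label{thm: shiu}
For every $r\ge1$ there is a constant $C_r$ with the following property. Let $g$ be multiplicative with $0\le g(n)\le r^{\omega(n)}$ for all $n$. Then, for $N\ge2$ and $N^{1/4}\le H\le N$,
\[
\sum_{N\le n\le N+H}g(n)\le C_r\,\frac H{\log N}\exp\Big(\sum_{p\le2N}\frac{g(p)}p\Big).
\]
\end{thm}

\begin{thebibliography}{99}

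\bibitem{abk_frontier} L.-P. Arguin, A. Bovier and N. Kistler, \emph{An ergodic theorem for the frontier of branching Brownian motion}, Electron. J. Probab. 18 (2013); arXiv:1201.1701.

\bibitem{abk_extremal} L.-P. Arguin, A. Bovier and N. Kistler, \emph{An ergodic theorem for the extremal process of branching Brownian motion}, arXiv:1209.6027 (2012).

\bibitem{aymone} M. Aymone, \emph{Sign changes of the partial sums of a random multiplicative function III: Average}, preprint (2024).

\bibitem{ahz} M. Aymone, W. Heap and J. Zhao, \emph{Sign changes of the partial sums of a random multiplicative function}, Bull. Lond. Math. Soc. 55 (2023).

\bibitem{bonami} A. Bonami, \emph{\'Etude des coefficients de Fourier des fonctions de $L^p(G)$}, Ann. Inst. Fourier 20 (1970), 335--402.

\bibitem{chung_hunt} K. L. Chung and G. A. Hunt, \emph{On the zeros of $\sum_1^n\pm1$}, Ann. of Math. 50 (1949), 385--400.

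\bibitem{gh} N. Geis and G. Hiary, \emph{Counting sign changes of partial sums of random multiplicative functions}, preprint (2023).

\bibitem{halasz} G. Hal\'asz, \emph{On random multiplicative functions}, in: Hubert Delange Colloquium, Publ. Math. Orsay 83 (1983), 74--96.

\bibitem{harper_low} A. J. Harper, \emph{Moments of random multiplicative functions, I: Low moments, better than squareroot cancellation, and critical multiplicative chaos}, Forum Math. Pi 8 (2020), e1.

\bibitem{harper_high} A. J. Harper, \emph{Moments of random multiplicative functions, II: High moments}, Algebra Number Theory 13 (2019), 2277--2321.

\bibitem{harper_as} A. J. Harper, \emph{Almost sure large fluctuations of random multiplicative functions}, Int. Math. Res. Not. (2023), 2095--2138.

\bibitem{klm} O. Klurman, Y. Lamzouri and M. Munsch, \emph{Sign changes of short character sums and real zeros of Fekete polynomials}, preprint (2024).

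\bibitem{lalley_sellke} S. P. Lalley and T. Sellke, \emph{A conditional limit theorem for the frontier of a branching Brownian motion}, Ann. Probab. 15 (1987), 1052--1061.

\bibitem{ltw} Y.-K. Lau, G. Tenenbaum and J. Wu, \emph{On mean values of random multiplicative functions}, Proc. Amer. Math. Soc. 141 (2013), 409--420.

\bibitem{nt} M. Nair and G. Tenenbaum, \emph{Short sums of certain arithmetic functions}, Acta Math. 180 (1998), 119--144.

\bibitem{shiu} P. Shiu, \emph{A Brun--Titchmarsh theorem for multiplicative functions}, J. Reine Angew. Math. 313 (1980), 161--170.

\bibitem{wintner} A. Wintner, \emph{Random factorizations and Riemann's hypothesis}, Duke Math. J. 11 (1944), 267--275.

\end{thebibliography}
\end{document}
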